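# $L^2$-torsion, measure equivalence, and lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lück, Sauer and Wegner conjectured that $L^2$-torsion is proportional under measure equivalence. They proved this for uniform couplings, under a determinant hypothesis. We prove it for arbitrary couplings under the same hypothesis. The method also gives unconditional results. It extends Olbrich's computation of the $L^2$-torsion of compact locally symmetric spaces to all torsion-free lattices. It proves the upper bound in the Bergeron–Venkatesh conjecture, with trivial coefficients, for lattices in $\mathrm{SL}_3(\mathbb R)$. It also shows that $L^2$-torsion vanishes for sofic groups of type F with an infinite amenable normal subgroup.

## 1. Introduction

Let $\Gamma$ be a group of type F, that is, one with a finite classifying space. Suppose it is $L^2$-acyclic, meaning that all its $L^2$-Betti numbers vanish. Its $L^2$-torsion is
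$$\rho^{(2)}(\Gamma)=-\sum_j(-1)^j\log\det\partial_j ,$$
where $\partial_j$ are the cellular differentials of $E\Gamma$ and $\det$ is the Fuglede–Kadison determinant.

Let $Z=G/K$ be a symmetric space of noncompact type, with $G$ connected, linear and semisimple. Put $m=\operatorname{rk}_{\mathbb C}G-\operatorname{rk}_{\mathbb C}K$. If $m>0$, torsion-free cocompact lattices are $L^2$-acyclic and satisfy
$$\rho^{(2)}(\Gamma)=T^{(2)}(Z)\operatorname{vol}(\Gamma\backslash Z).\tag{1}$$
Olbrich [Ol] showed that $T^{(2)}(Z)\neq0$ exactly when $m=1$, and that its sign is then $(-1)^{(\dim Z-1)/2}$. His analytic torsion agrees with the one above by [BFKM].

For $L^2$-Betti numbers, proportionality extends to all lattices, and even to all measure equivalent groups [Ga]. A *coupling* of $\Gamma$ and $\Lambda$ is a standard measure space $\Omega$ with commuting free measure-preserving actions of both groups, each with a fundamental domain of finite positive measure. Its *index* is $c=\operatorname{vol}(\Omega/\Gamma)/\operatorname{vol}(\Omega/\Lambda)$. Following [Lü2, Question 7.35], Lück, Sauer and Wegner conjectured that $\rho^{(2)}(\Gamma)=c\,\rho^{(2)}(\Lambda)$ [LSW, Conjecture 1.2].

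We use the following condition on a probability-measure-preserving (p.m.p.) action $\Gamma\curvearrowright X$.

> **(Det)** Every matrix over the algebraic crossed product $L^\infty(X,\mathbb Z)\rtimes\Gamma$ has Fuglede–Kadison determinant at least $1$.

When $X$ is a point, this is Lück's determinant conjecture for $\Gamma$. For free actions it is the measure-theoretic determinant conjecture of [LSW]. It holds for sofic actions [EL], which include all Bernoulli shifts of sofic groups [EL, Pă].

### Previously known results

* Lück, Sauer and Wegner proved their conjecture for *uniform* couplings, those with bounded cocycles, assuming that all free p.m.p. actions of $\Gamma$ satisfy (Det).
* For non-cocompact lattices, (1) was proved by Lück and Schick [LS] for odd-dimensional real hyperbolic spaces. Kammeyer [Ka1] proved it for even $m$, where both sides vanish. This left open higher rank with $m$ odd, for example $\mathrm{SL}_3(\mathbb Z)$.
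* Bergeron and Venkatesh [BV, Conjecture 1.3] predict that, in congruence towers with $m=1$, torsion homology grows at rate $|T^{(2)}(Z)|$ in degree $(\dim Z-1)/2$ and subexponentially in other degrees. Lê [Lê] proved the upper bound for 3-manifolds. In higher rank, subexponential growth is known below the $\mathbb Q$-rank [ABFG] and in degree one [Sl].
* The $L^2$-torsion vanishes in the presence of an infinite *elementary* amenable normal subgroup [We], and for infinite amenable groups [LT]. The case of a general amenable normal subgroup is listed as open in [KKL].

### New results

**Theorem A.** Let $\Gamma$ and $\Lambda$ be groups of type F, with $\Gamma$ being $L^2$-acyclic. Let $\Omega$ be any coupling of index $c$ such that $\Gamma\curvearrowright\Omega/\Lambda$ satisfies (Det). Then $\Lambda$ is $L^2$-acyclic, both groups satisfy the determinant conjecture, and
$$\rho^{(2)}(\Gamma)=c\,\rho^{(2)}(\Lambda).$$

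No boundedness or integrability is required of the coupling. Our hypothesis follows from the determinant hypothesis of Lück, Sauer and Wegner; see [LSW, §3.2].

**Theorem B.** If $m>0$, then (1) holds for every torsion-free lattice $\Gamma<G$. In particular, $\rho^{(2)}(\Gamma)\ne0$ if and only if $m=1$.

More generally, let $G$ be a locally compact second countable group acting continuously, properly, cocompactly and isometrically on a proper CAT(0) space. Consider its sofic lattices of type F. If one is $L^2$-acyclic, then all are, and $\rho^{(2)}(\Gamma)/\operatorname{covol}(\Gamma)$ is the same for all of them.

Thus a torsion-free finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, has nonzero $L^2$-torsion exactly when $n=3$ or $4$.

A sequence of finite-index subgroups $\Gamma_i<\Gamma$ is *Farber* if each $\gamma\neq1$ fixes $o([\Gamma:\Gamma_i])$ points of $\Gamma/\Gamma_i$. Nested normal subgroups with trivial intersection are an example.

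**Theorem C.** Let $\Gamma$ be a torsion-free lattice in $\mathrm{SL}_3(\mathbb R)$ or $\mathrm{SL}_2(\mathbb C)\times\mathrm{SL}_2(\mathbb R)$, cocompact or not. For every Farber sequence,
$$\limsup_i\frac{\log|H_2(\Gamma_i;\mathbb Z)_{\rm tors}|}{\operatorname{vol}(\Gamma_i\backslash Z)}\le T^{(2)}(Z).$$
In every other degree the corresponding limit is zero.

**Theorem D.**

(a) Let $\Gamma$ be a sofic group of type F with an infinite amenable normal subgroup. Then $\rho^{(2)}(\Gamma)=0$. It suffices that $\Gamma$ has an amenable subgroup all of whose finite intersections of conjugates are infinite.

(b) Let $M$ be a closed connected oriented smooth $n$-manifold with sofic fundamental group and $L^2$-acyclic universal cover. Then
$$|\rho^{(2)}(\widetilde M)|\le(n+1)2^n\,\|M\|_{\mathbb Z}^\infty .$$
Here $\|M\|_{\mathbb Z}^\infty$ is the stable integral simplicial volume: the infimum, over finite covers, of the $\ell^1$-norm of an integral fundamental cycle divided by the degree.

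We do not remove (Det) from Theorem A. A recent preprint [OAI] gives a counterexample to the determinant conjecture for general groups, so (Det) should be regarded as a genuine hypothesis. We also do not prove the lower bound in the Bergeron–Venkatesh conjecture. Theorems B, C and D depend on no conjecture.

### Method

For a rational subspace $V\subset\mathbb R^k$, let $\operatorname{ht}_0V$ be the logarithm of the covolume of $V\cap\mathbb Z^k$. This is Schmidt's height [Sc]. If $A$ is an integer matrix and $\det'A$ is the product of its nonzero singular values, then
$$\log|(\operatorname{coker}A)_{\rm tors}|=\log{\det}'A-\operatorname{ht}_0(\ker A)-\operatorname{ht}_0(\operatorname{im}A).\tag{2}$$
So the right side depends only on the cokernel.

We construct a height for Hilbert modules from (Det) alone (§3). We then show that the analogue of the right side of (2) is monotone under split embeddings of cokernels, even unbounded ones (§4). The unbounded maps cause no harm because they enter only as off-diagonal entries of triangular matrices. In an $L^2$-acyclic complex the heights cancel in the alternating sum, leaving the $L^2$-torsion. We use only upper semicontinuity of determinants. Continuity fails in general, even along residual chains [Ka2].

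## 2. Measured chain complexes

Fix a p.m.p. action of a countable group $\Gamma$ on a standard probability space $(X,\mu)$. The action need not be free. Null sets are ignored.

A *cell set* is a standard Borel space $S$ over $X$, with countable fibres $S_x$ and a compatible free $\Gamma$-action. We require a fundamental domain of finite measure $|S|$ for the measure $\int\#(\,\cdot\cap S_x)\,d\mu(x)$. By the Lusin–Novikov theorem, $S$ is isomorphic to an invariant subset of $X\times\Gamma\times\mathbb N$.

An *operator* $\ell^2S\to\ell^2S'$ is an essentially bounded, measurable, equivariant field of operators $\ell^2(S_x)\to\ell^2(S'_x)$. The operators on $\ell^2S$ form a finite von Neumann algebra with trace
$$\operatorname{tr}T=\int_{S/\Gamma}\langle Ts,s\rangle .$$
For $S=X\times\Gamma$ this is the von Neumann crossed product of the action.

A *module* $V\subset\ell^2S$ is the range of a projection $\operatorname{pr}_V$ in this algebra, and $\dim V=\operatorname{tr}\operatorname{pr}_V$. We write $V_i\to V$ if the projections converge in the norm $\|T\|_2=\operatorname{tr}(T^*T)^{1/2}$. A *coordinate projection* is the projection onto an invariant subset of $S$. For an operator, $\operatorname{im}T$ always denotes the closure of the image.

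### Determinants

For an operator $T:U\to W$ between modules, let $\nu_T$ be the spectral measure of $|T|$ with respect to the trace. Put
$$\operatorname{ld}T=\int_{(0,\infty)}\log s\;d\nu_T(s)\in[-\infty,\infty).$$
Then $\operatorname{ld}T=\operatorname{ld}T^*\le\dim U\cdot\log^+\|T\|$. Since $\log s\le s$, the Cauchy–Schwarz inequality gives
$$\operatorname{ld}T\le(\dim\operatorname{im}T)^{1/2}\,\|T\|_2.\tag{3}$$

We use additivity of dimension and two standard rules, valid over any finite von Neumann algebra [Lü2, Theorem 3.14].

* **Product rule.** If $T$ has dense image and $T'$ is injective, then $\operatorname{ld}(T'T)=\operatorname{ld}T'+\operatorname{ld}T$.
* **Triangular rule.** If $T_1$ has dense image and $T_2$ is injective, then $\operatorname{ld}\begin{pmatrix}T_1&*\\0&T_2\end{pmatrix}=\operatorname{ld}T_1+\operatorname{ld}T_2$.

**Lemma 2.1.**

(a) For composable operators, $T(\ker T'T)$ is dense in $\operatorname{im}T\cap\ker T'$, and
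$$\operatorname{ld}T+\operatorname{ld}(T'|\operatorname{im}T)=\operatorname{ld}(T'T)+\operatorname{ld}(T|\ker T'T).$$

(b) If $T$ is defined on $U$ and $\ker T\subset U_0\subset U$, then
$$\operatorname{ld}T\le\operatorname{ld}(T|U_0)+(\dim U-\dim U_0)\log^+\|T\|.$$

(c) Suppose $\sup\|T_i\|<\infty$ and $\|T_i-T\|_2\to0$. Then $\limsup\operatorname{ld}T_i\le\operatorname{ld}T$. If also $\inf\operatorname{ld}T_i>-\infty$, then $\ker T_i\to\ker T$ and $\operatorname{im}T_i\to\operatorname{im}T$.

*Proof.* (a) Put $K=\ker T'T$ and $J=\operatorname{im}T\cap\ker T'$. Both $\overline{TK}\subset J$ and $J$ have dimension $\dim\operatorname{im}T-\dim\operatorname{im}T'T$, so they are equal. As an operator $K\oplus K^\perp\to J\oplus(\operatorname{im}T\ominus J)$, the operator $T$ is triangular. Its second diagonal entry $T_2$ is injective with dense image. Hence
$$\operatorname{ld}T=\operatorname{ld}(T|K)+\operatorname{ld}T_2,\qquad \operatorname{ld}(T'T)=\operatorname{ld}T_2+\operatorname{ld}(T'|\operatorname{im}T).$$

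(b) By dimension, the preimage of $\overline{TU_0}$ is $U_0$. So the triangular rule applies with first diagonal entry $T:U_0\to\overline{TU_0}$. Bound the second entry using its norm.

(c) This is Lück's argument [Lü1]. The measures $\nu_{T_i}$ converge weakly to $\nu_T$. The function equal to $\log s$ for $s>0$ and to $0$ at $0$ is upper semicontinuous, which gives the first claim. A lower bound on $\operatorname{ld}T_i$ gives $\nu_{T_i}((0,\delta))=O(1/|\log\delta|)$ uniformly in $i$. The kernel projections are therefore approximated in $\|\cdot\|_2$, uniformly in $i$, by fixed continuous functions of $T_i^*T_i$. So they converge. For images, apply this to the adjoints. ∎

### Integral maps

An *integral map* $f:S\to S'$ is a measurable equivariant field of homomorphisms $\mathbb Z[S_x]\to\mathbb Z[S'_x]$. It is *bounded* if its rows and columns have uniformly bounded $\ell^1$-norms. A bounded integral map is an operator, and its adjoint is again a bounded integral map.

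**Lemma 2.2.** Let $f:S\to S'$ be an integral map.

(a) There are coordinate projections $p_k\uparrow1$ such that each $fp_k$ is a finite matrix over $L^\infty(X,\mathbb Z)\rtimes\Gamma$. In particular, $fp_k$ is bounded.

(b) The map $f$ defines an affiliated operator, compatibly with sums and composition.

(c) If $g:S''\to S'$ is integral and $f_x(\mathbb Z[S_x])\subset g_x(\mathbb Z[S''_x])$ for all $x$, then $f=gu$ for an integral map $u$.

(d) If (Det) holds and $f$ is bounded, then $\operatorname{ld}f\ge0$.

*Proof.* Embed the cell sets in $X\times\Gamma\times\mathbb N$, and enumerate the countable group $\mathbb Z[\Gamma\times\mathbb N]$.

(a) Keep the orbits of those $(x,1,i)$ for which $i\le k$ and $f(x,1,i)$ is among the first $k$ elements.

(b) The sequence $fp_k$ is Cauchy in measure. Its limit $\hat f$ satisfies $\hat fp=fp$ for every coordinate projection $p$ with $fp$ bounded. Additivity follows. For a composition $gf$, take truncations $r_k$ for $g$. Shrink $p_k$ to the cells whose images are supported in $r_k$. These projections still increase to $1$, and $\widehat{gf}$ and $\hat g\hat f$ agree on each of them.

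(c) On a fundamental domain, choose the first preimage in the enumeration. Extend equivariantly.

(d) Apply Lemma 2.1(c) to $fp_k\to f$. ∎

A *complex* $C$ is a chain complex of cell sets, of finite length, with **bounded** integral differentials. Chain maps and homotopies are **arbitrary** integral maps. We call $C$ a *retract* of $D$ if there are chain maps $f:C\to D$ and $g:D\to C$ with $gf$ homotopic to the identity.

The $L^2$-Betti numbers of $C$ are $\dim\ker\partial_j-\dim\operatorname{im}\partial_{j+1}$. They can be computed over the algebra of affiliated operators. By Lemma 2.2(b), those of a retract of $D$ are at most those of $D$. For an $L^2$-acyclic complex with finite $\operatorname{ld}\partial_j$, put
$$\rho^{(2)}(C)=-\sum_j(-1)^j\operatorname{ld}\partial_j.$$

A *resolution* is a complex in nonnegative degrees whose fibres resolve $\mathbb Z$, with every $0$-cell augmented to $1$. By Lemma 2.2(c), the comparison theorem of homological algebra holds. It has three consequences.

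* Any two resolutions are homotopy equivalent.
* A resolution is a retract of any nonnegatively graded augmented complex to which it admits an augmentation-preserving chain map.
* A chain map inducing isomorphisms on the homology of the fibres is a homotopy equivalence, since its cone is contractible.

## 3. Heights

For modules $V\subset\ell^2S$ and $V'\subset\ell^2S'$, regard $V\oplus V'$ as a module in $\ell^2(S\sqcup S')$.

**Definition.** A *height* assigns a number $\operatorname{ht}V\in[0,\infty]$ to each module $V\subset\ell^2S$, invariantly under isomorphisms of cell sets, subject to three axioms.

* **(H1)** $\operatorname{ht}0=0$, and $\operatorname{ht}V\le\operatorname{ht}(V\oplus V')$, with equality if $V'$ is $0$ or $\ell^2S'$.
* **(H2)** If $\operatorname{ht}V<\infty$ and $A$ is a bounded integral map on $S$, then
$$\operatorname{ht}\big((V\cap\ker A)\oplus\overline{AV}\big)\le\operatorname{ht}V+\operatorname{ld}(A|V).$$
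* **(H3)** If $V_i\to V$, then $\operatorname{ht}V\le\liminf\operatorname{ht}V_i$.

Extending $A$ by zero lets us apply (H2) to one summand while carrying the others along.

**Proposition 3.1.** A height exists if and only if (Det) holds.

A height gives (Det), by (H2) with $V=\ell^2S$. For the converse we construct one.

We work with polynomials in a central variable $z$ whose coefficients are operators. An *elementary factor* is a polynomial $\Delta_e(z)=ze+(1-e)$, where $e$ is any projection. Note that $\Delta_e(z^2)=\Delta_e(z)^2$.

A *certificate* for $V\subset\ell^2S$ is a polynomial $F(z):E\to\ell^2S$, where $E=\ell^2S_0$ for some cell set $S_0$, with two properties:

1. $F(0)$ is injective and $\operatorname{im}F(0)=V$.
2. For some product $Q(z)$ of elementary factors on $E$, all coefficients of $F(z)Q(z)$ are bounded integral maps.

Its *cost* is $\operatorname{ld}F(0)$.

**Lemma 3.2.** Under (Det), every certificate has nonnegative cost.

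*Proof.* For a polynomial $M$ on $E$, let $M_{[k]}$ be multiplication by $M$ on $E_k=E[z]/z^k\cong E^k$. These operators have norms bounded independently of $k$. Say that $M$ *has rate* $\lambda\in\mathbb R$ if, for some $c$ and all large $k$,
$$\operatorname{im}M_{[k]}\supset z^cE_k,\qquad\operatorname{ld}M_{[k]}\le\lambda k+O(1).$$
The identity has rate $0$. Suppose $M$ has rate $\lambda$.

*Claim 1. If $U(0)$ is injective with dense image, then $UM$ has rate $\lambda+\lambda'$ for every real $\lambda'\ge\operatorname{ld}U(0)$.*

The operator $U_{[k]}$ is triangular with diagonal entries $U(0)$. It is injective and maps $z^cE_k$ densely into itself, which gives the condition on images. Write $\operatorname{im}M_{[k]}=z^cE_k\oplus I$, where $I$ lies in degrees below $c$. The product and triangular rules give
$$\operatorname{ld}(UM)_{[k]}=\operatorname{ld}M_{[k]}+(k-c)\operatorname{ld}U(0)+\operatorname{ld}(U_{[c]}|I).$$
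The last term is bounded above independently of $k$.

*Claim 2. $\Delta_eM$ has rate $\lambda$.*

Since $\Delta_e\Delta_{1-e}=z$, the module $\operatorname{im}(\Delta_eM)_{[k]}$ contains $z^{c+1}E_k$. Let $e'$ be the projection of $E_k$ with kernel $z^{k-1}(1-e)E$. For large $k$ this kernel lies in $\operatorname{im}(\Delta_eM)_{[k]}$. Lemma 2.1(b), applied to the adjoint, gives
$$\operatorname{ld}(\Delta_eM)_{[k]}\le\operatorname{ld}\big(e'(\Delta_eM)_{[k]}\big)+O(1).$$
Now $e'(\Delta_e)_{[k]}$ is the truncation $E_k\to E_{k-1}$ followed by an isometry. So the right side equals $\operatorname{ld}M_{[k-1]}+O(1)$. This proves Claim 2.

Let $\dagger$ denote the coefficientwise adjoint, and consider
$$M=(FQ)^\dagger(FQ)=Q^\dagger(F^\dagger F)Q.$$
By the two claims, $M$ has rate $\lambda$ for every real $\lambda\ge2\operatorname{ld}F(0)$. Each $M_{[k]}$ is a bounded integral map, so $\operatorname{ld}M_{[k]}\ge0$. Hence every such $\lambda$ is nonnegative. ∎

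**Lemma 3.3.** Suppose $V$ has a certificate of cost $\beta$, and $A$ is a bounded integral map. Then $(V\cap\ker A)\oplus\overline{AV}$ has a certificate of cost $\beta+\operatorname{ld}(A|V)$.

*Proof.* Let $F$ be the certificate, with accompanying product $Q$. Let $e$ project onto $\ker AF(0)$, and put
$$F'(z)=\begin{pmatrix}z\\A\end{pmatrix}F(z^2)\,(z^{-1}e+1-e).$$
This is a polynomial because $AF(0)e=0$. Multiplying on the right by $\Delta_e(z)Q(z^2)$ gives bounded integral coefficients. The constant term $F'(0)$ is the direct sum of $F(0)|eE$ and $AF(0)|(1-e)E$. It is injective, and Lemma 2.1(a) gives its image and determinant. ∎

*Proof of Proposition 3.1.* Assume (Det). Define $\operatorname{ht}V$ as the infimum of the numbers $\beta$ with the following property. There are modules $V_i\to V$ in $\ell^2S$, and modules $V_i'$ in arbitrary $\ell^2S_i'$, such that each $V_i\oplus V_i'$ has a certificate of cost at most $\beta$.

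Lemma 3.2 gives $\operatorname{ht}\ge0$, and a diagonal argument gives (H3).

Take such a sequence and a bounded integral map $A$. Lemma 3.3 gives certificates for
$$(V_i\cap\ker A)\oplus\overline{AV_i}\oplus V_i'$$
of cost at most $\beta+\operatorname{ld}(A|V_i)$. Costs are nonnegative, so $\operatorname{ld}(A|V_i)\ge-\beta$. Lemma 2.1(c), applied to $A\operatorname{pr}_{V_i}$, now gives
$$V_i\cap\ker A\to V\cap\ker A,\qquad\overline{AV_i}\to\overline{AV},\qquad\limsup\operatorname{ld}(A|V_i)\le\operatorname{ld}(A|V).$$
This proves (H2).

For (H1), run the same argument on a sequence $W_i\to V\oplus V'$, with $A$ the coordinate projection onto $\ell^2S'$. The cost does not increase. The modules $W_i\cap\ker A$ lie in $\ell^2S$ and converge to $V$. So $\operatorname{ht}V\le\operatorname{ht}(V\oplus V')$. The remaining assertions hold because adding zero rows or an identity block to a certificate does not change its cost, and the empty certificate has cost $0$. ∎

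## 4. The invariance theorem

Fix any height. For a bounded integral map $A$, define
$$t(A)=\operatorname{ld}A-\operatorname{ht}(\ker A\oplus\operatorname{im}A).$$
By (H1) and (H2),
$$0\le t(A)\le\operatorname{ld}A.\tag{4}$$

The hypothesis of the next theorem expresses that the fibrewise cokernel of $A$ is a direct summand of that of $B$.

**Theorem 4.1.** Let $A:S_1\to S_0$ and $B:R_1\to R_0$ be bounded integral maps. Suppose there are integral maps $f_i:S_i\to R_i$, $g_i:R_i\to S_i$ and $h:S_0\to S_1$, not necessarily bounded, such that
$$f_0A=Bf_1,\qquad g_0B=Ag_1,\qquad g_0f_0=1+Ah.$$
Then $t(A)\le t(B)$.

*Proof.* Write $K_A,I_A,K_B,I_B$ for the kernels and closed images, and put $\beta=\operatorname{ht}(K_A\oplus I_A)$. We must show
$$\operatorname{ht}(K_B\oplus I_B)\le\beta+\operatorname{ld}B-\operatorname{ld}A.\tag{5}$$

**Step 1: truncate $f_0$ and $h$.** Choose a coordinate projection $p$ on $S_0$ such that $f_0p$ and $hp$ are bounded. By Lemma 2.2(a), $\varepsilon=\operatorname{tr}(1-p)$ can be arbitrarily small. The module
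$$L=I_A\cap p\,\ell^2S_0$$
has codimension at most $\varepsilon$ in $I_A$. Applying (H2) to the contraction $1-p$, and then (H1), gives
$$\operatorname{ht}(K_A\oplus L\oplus\ell^2R_1)\le\beta.$$
The identity $f_0A=Bf_1$ holds for affiliated operators. It implies $(1-\operatorname{pr}_{I_B})f_0\operatorname{pr}_{I_A}=0$. Hence $f_0p$ maps $L$ into $I_B$.

**Step 2: produce $I_B$.** On $L\oplus\ell^2R_1$, define
$$\Phi(y,u)=f_0py-Bu,\qquad\pi(y,u)=y,\qquad N=\ker\Phi.$$
Then $\operatorname{im}\Phi=I_B$, so $\dim N=\dim L+\dim K_B$. The kernel of $\pi|N$ is $0\oplus K_B$. Therefore $\pi N$ is dense in $L$.

The operator $(\Phi,\pi)$ is triangular in two ways:

* as an operator $\ell^2R_1\oplus L\to I_B\oplus L$, with diagonal entries $-B$ and $1$;
* as an operator $N\oplus N^\perp\to L\oplus I_B$, with diagonal entries $\pi|N$ and $\Phi|N^\perp$.

The triangular rule gives $\operatorname{ld}\Phi+\operatorname{ld}(\pi|N)=\operatorname{ld}B$. All three terms are finite, because $\operatorname{ld}B\ge0$. Applying (H2) to $\Phi$ yields
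$$\operatorname{ht}(K_A\oplus N\oplus I_B)\le\beta+\operatorname{ld}B-\operatorname{ld}(\pi|N).\tag{6}$$

**Step 3: truncate $g_1$.** Choose a coordinate projection $q$ on $R_1$ with $g_1q$ bounded, and put $\varepsilon'=\operatorname{tr}(1-q)$. Set
$$N_q=N\cap(L\oplus q\,\ell^2R_1),\qquad K_q=K_B\cap q\,\ell^2R_1.$$
These have codimension at most $\varepsilon'$ in $N$ and $K_B$. As in Step 1, (6) remains true with $N_q$ in place of $N$ on the left.

Define the bounded integral map $\Psi(y,u)=g_1qu-hpy$. On $N_q$ we have $f_0y=Bu$. Computing with affiliated operators,
$$y+Ahy=g_0f_0y=g_0Bu=Ag_1u.$$
Thus $A\Psi=\pi$ on $N_q$.

**Step 4: produce $K_q$.** The bounded integral shear $(n,w)\mapsto(n,w+\Psi n)$ restricts to an isomorphism
$$\sigma:N_q\oplus K_A\longrightarrow P=\{(n,w)\in N_q\oplus\ell^2S_1:\ \pi n=Aw\}.$$
Let $a:P\to N_q$ and $b:P\to\ell^2S_1$ be the two projections, and put $W=\operatorname{im}b$. The kernel of $b$ is $K_q$, padded with zero coordinates. Applying (H2) to $\sigma$ and to $b$, and then (H1), gives
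$$\operatorname{ht}(K_q\oplus I_B)\le\operatorname{ht}(K_A\oplus N_q\oplus I_B)+\operatorname{ld}\sigma+\operatorname{ld}b.\tag{7}$$

We now compute $\operatorname{ld}\sigma+\operatorname{ld}b$. The operator $a\sigma$ is an orthogonal projection, and $\sigma$ is the identity on its kernel. The operator $\pi a=Ab$ has kernel $K_q\oplus K_A$, on which both $a$ and $b$ are partial isometries. Three applications of Lemma 2.1(a) give
$$\operatorname{ld}\sigma+\operatorname{ld}a=0,$$
$$\operatorname{ld}a+\operatorname{ld}(\pi|N_q)=\operatorname{ld}(\pi a)=\operatorname{ld}b+\operatorname{ld}(A|W).$$
The module $W$ contains $K_A$, and $\overline{AW}=\overline{\pi N_q}$ has codimension at most $\varepsilon+\varepsilon'$ in $I_A$. So $W$ has codimension at most $\varepsilon+\varepsilon'$ in $\ell^2S_1$. By Lemma 2.1(b),
$$\operatorname{ld}(A|W)\ge\operatorname{ld}A-(\varepsilon+\varepsilon')\log^+\|A\|.$$
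Consequently
$$\operatorname{ld}\sigma+\operatorname{ld}b\le\operatorname{ld}(\pi|N_q)-\operatorname{ld}A+(\varepsilon+\varepsilon')\log^+\|A\|.\tag{8}$$

**Step 5: pass to the limit.** Combining (6), (7) and (8),
$$\operatorname{ht}(K_q\oplus I_B)\le\beta+\operatorname{ld}B-\operatorname{ld}A+\big[\operatorname{ld}(\pi|N_q)-\operatorname{ld}(\pi|N)\big]+(\varepsilon+\varepsilon')\log^+\|A\|.$$
Keep $p$ fixed and let $q\uparrow1$. Then $N_q\to N$ and $K_q\to K_B$. By Lemma 2.1(c), the bracket has upper limit at most $0$. By (H3), inequality (5) holds up to the error $\varepsilon\log^+\|A\|$. Finally let $\varepsilon\to0$. ∎

For a complex $C$ and a set $J\subset\mathbb Z$, put
$$t_J(C)=t\Big(\bigoplus_{j\in J}\partial_{j+1}\Big).$$
We write $t_j$ when $J=\{j\}$, and $t_{\rm ev}$, $t_{\rm odd}$ for the two parity classes.

**Theorem 4.2.** Assume (Det), and fix a height.

(a) If $C$ is a retract of $D$, then $t_J(C)\le t_J(D)$ for every $J$.

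(b) If $C$ is $L^2$-acyclic, then $\rho^{(2)}(C)=t_{\rm ev}(C)-t_{\rm odd}(C)$.

(c) Homotopy equivalent $L^2$-acyclic complexes have the same $L^2$-torsion.

(d) If $C$ is $L^2$-acyclic and is a retract of $D$, then $|\rho^{(2)}(C)|\le\sum_j\operatorname{ld}\partial_j^D$.

*Proof.* (a) Write $gf=1+\partial h+h\partial$. Take
$$A=\partial^C_{j+1},\qquad B=\begin{pmatrix}\partial^D_{j+1}\\0\end{pmatrix}:D_{j+1}\to D_j\oplus C_{j-1},$$
$$f_0=\begin{pmatrix}f\\\partial\end{pmatrix},\qquad g_0=(g,\,-h),\qquad f_1=f,\qquad g_1=g.$$
These satisfy the three identities of Theorem 4.1. Take the direct sum over $j\in J$. By (H1), the zero rows of $B$ do not affect $t$.

(b) By acyclicity, the height term in both $t_{\rm ev}$ and $t_{\rm odd}$ is $\operatorname{ht}\big(\bigoplus_j\ker\partial_j\big)$. It is finite, so it cancels.

Parts (c) and (d) follow from (a), (b) and (4). ∎

## 5. Measure equivalence and lattices

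### Proof of Theorem A

Scale the measure on $\Omega$ so that $X=\Omega/\Lambda$ has measure $1$. Then $\Omega\to X$ is a cell set with $|\Omega|=c$.

Let $C$ be the constant field of cellular chain complexes of $E\Gamma$. Let $D$ be the field of cellular chain complexes of the fibres of
$$\Omega\times_\Lambda E\Lambda\longrightarrow X.$$
Both are resolutions, so they are homotopy equivalent. In particular $D$ is $L^2$-acyclic.

A matrix over $\mathbb Z\Gamma$ gives a bounded integral map with the same spectral measure. A matrix over $\mathbb Z\Lambda$ gives a bounded integral map between finite unions of copies of $\Omega$. By the formula for the trace, its spectral measure is multiplied by $c$.

By Lemma 2.2(d), both groups therefore satisfy the determinant conjecture. Moreover $\Lambda$ is $L^2$-acyclic, and Theorem 4.2(c) gives
$$\rho^{(2)}(\Gamma)=\rho^{(2)}(C)=\rho^{(2)}(D)=c\,\rho^{(2)}(\Lambda).\qquad∎$$

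### Proof of Theorem B

We do not know (Det) for the usual coupling of two lattices. Instead we compare each lattice with a single $G$-invariant random complex, built from Poisson processes.

A *tuple complex* $\Sigma$ on a cell set $Y$ consists of finitely many invariant measurable sets $\Sigma_j$ of $(j+1)$-tuples in the fibres of $Y$. They must be closed under deleting entries, and each vertex must occur in a uniformly bounded number of tuples. The usual simplicial differential gives an augmented complex $C(\Sigma)$.

Let $G$ act on the CAT(0) space $Z$ as in the general statement. Fix $o\in Z$. Rescaling if necessary, assume that every point of $Z$ is within $1/4$ of the orbit $Go$. Give $G$ the pseudometric $d(go,g'o)$.

Let $X$ be the probability space of independent Poisson processes $\Pi_1,\Pi_2,\dots$ on $G$, with Haar intensity and independent uniform marks in $[0,1]$. Construct a set $Y\subset G$ in stages. At stage $i$, add each point of $\Pi_i$ that has distance at least $1$ from all previously chosen points and from all other points of $\Pi_i$. Then $Y$ is $1$-separated.

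For each $g$ in a countable dense subset of $G$, almost surely some $\Pi_i$ has exactly one point in $B(g,2)$, and this point lies in $B(g,1/2)$. It is either chosen or within distance $1$ of a chosen point. Hence $Y$ is $3/2$-dense in $G$, and the open balls $B(yo,2)$, $y\in Y$, cover $Z$.

Let $\Sigma$ be the nerve of this cover, with the vertices of each simplex ordered by their marks. It has uniformly bounded degree. It is contractible by the nerve theorem, since balls are convex. The whole construction is $G$-equivariant.

Let $\Gamma<G$ be a sofic lattice of type F, with fundamental domain $\mathcal F\subset G$. Restricting the processes to the translates of $\mathcal F$ identifies $\Gamma\curvearrowright X$ with a Bernoulli shift. So (Det) holds.

For a bounded Borel function $\psi\ge0$, consider the measure on $G$ given by
$$U\longmapsto\mathbb E\sum_{\sigma\in\Sigma_j,\ \sigma_0\in U}\big\langle\psi(|\partial_j|)\sigma,\sigma\big\rangle,$$
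where $\sigma_0$ is the first vertex of $\sigma$. It is left invariant and locally finite, so it is a multiple of Haar measure. The multiple does not involve $\Gamma$. The value of this measure on $\mathcal F$ is $\operatorname{tr}\psi(|\partial_j|)$.

Taking $\psi=1$ shows that each $\Sigma_j$ is a cell set for $\Gamma$. Thus $C(\Sigma)$ is a resolution. Its spectral measures are $\operatorname{covol}(\Gamma)$ times measures independent of $\Gamma$. It is homotopy equivalent to the constant field $C_*(E\Gamma)$. The general statement now follows from Theorem 4.2(c).

In the semisimple case, torsion-free lattices are of type F [BGS]. They are finitely generated and linear, hence residually finite, hence sofic. A torsion-free cocompact lattice exists [Bo]. If $m>0$, it is $L^2$-acyclic and satisfies (1). Therefore all torsion-free lattices do. ∎

## 6. Proof of Theorem D

Small homotopy retracts were used to bound torsion growth in [Sa] and [LLMSU]. Theorem 4.2(d) lets us use them for $L^2$-torsion.

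In a simplicial differential $\partial_j$, each column has $\ell^2$-norm at most $j+1$. So (3) gives
$$\operatorname{ld}\partial_j\le(j+1)\,|\Sigma_j|^{1/2}\min\big(|\Sigma_j|,|\Sigma_{j-1}|\big)^{1/2}.\tag{9}$$

Let $\varphi:Y\to Y$ be a measurable equivariant map over $X$ whose point preimages have bounded size. The images of the tuples of $\Sigma$ form a tuple complex $\varphi\Sigma$. Any resolution that maps to $C(\Sigma)$, preserving augmentations, is then a retract of $C(\varphi\Sigma)$.

**(a)** Let $N<\Gamma$ be the amenable subgroup, and let $X$ be a free Bernoulli shift. Choose an augmentation-preserving $\mathbb Z\Gamma$-chain map from $C_*(E\Gamma)$ to the homogeneous bar resolution. Its image lies in a subcomplex $\Sigma$ with finitely many orbits of tuples. Regard $\Sigma$ as a tuple complex on $Y=X\times\Gamma$.

By [OW], the orbit relation of $N$ on $X$ is an increasing union of equivalence relations $\mathcal R_k$, each with classes of bounded size. Let $s_k:X\to X$ measurably select one point in each class. Define
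$$\varphi_k(x,a)=(x,b),\qquad\text{where }b^{-1}x=s_k(a^{-1}x).$$

Fix $x$ and a tuple $(a_0,\dots,a_j)$ of $\Sigma$. Let $u$ belong to the infinite group $\bigcap_ia_iNa_i^{-1}$. Then $(ua_i)^{-1}x$ and $a_i^{-1}x$ lie in the same $N$-orbit for each $i$. So for large $k$, the tuples $(ua_0,\dots,ua_j)$ and $(a_0,\dots,a_j)$ over $x$ have the same image under $\varphi_k$.

Thus the number $n_k(\sigma)$ of tuples with the same image as $\sigma$ tends to infinity pointwise. By dominated convergence,
$$|(\varphi_k\Sigma)_j|=\int_{\Sigma_j/\Gamma}\frac1{n_k}\longrightarrow0.$$
The constant field $C_*(E\Gamma)$ is a retract of every $C(\varphi_k\Sigma)$. It is therefore $L^2$-acyclic. By Theorem 4.2(d) and (9), its $L^2$-torsion is zero.

**(b)** Take $X$ to be a point and $\Gamma=\pi_1M$. Choose an integral fundamental cycle involving $k$ singular simplices. Let $D\subset C_*^{\rm sing}(\widetilde M)$ be spanned by all lifts of all their faces. Then $|D_j|\le\binom{n+1}{j+1}k$.

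By Poincaré duality, cap product with this cycle is a $\mathbb Z\Gamma$-chain homotopy equivalence
$$\operatorname{Hom}_{\mathbb Z\Gamma}\big(C^{\rm sing}_{n-*}(\widetilde M),\mathbb Z\Gamma\big)\longrightarrow C^{\rm sing}_*(\widetilde M).$$
Its image lies in $D$. Hence the cellular chain complex of $\widetilde M$ is a retract of $D$. The estimate (9) applies equally to $D$, so Theorem 4.2(d) gives
$$|\rho^{(2)}(\widetilde M)|\le\sum_j(j+1)\binom{n+1}{j+1}k=(n+1)2^nk.$$
Apply this to all finite covers of $M$, using that $L^2$-torsion is multiplied by the degree of the cover. ∎

## 7. Proof of Theorem C

Let $\Gamma$ be a torsion-free lattice in the semisimple group $G$, and put $n=\dim Z$. Keep $X$, $Y$ and $\Sigma$ from §5. Let $(\Gamma_i)$ be a Farber sequence, put $d_i=[\Gamma:\Gamma_i]$, and fix a nonprincipal ultrafilter $\omega$. We apply §4 to a second height, which sees the finite covers.

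**Proposition 7.1.** There is a height with the following additional properties.

1. $\operatorname{ht}(V\oplus V')=\operatorname{ht}V+\operatorname{ht}V'$.
2. $\operatorname{ht}V^\perp=\operatorname{ht}V$.
3. For the constant field $C=C_*(E\Gamma)$ and every $j$,
$$\lim_\omega\frac{\log|H_j(\Gamma_i;\mathbb Z)_{\rm tors}|}{d_i}\le t_j(C).$$

*Proof.* Write $X=X_0^\Gamma$. The von Neumann crossed product has a trace-preserving embedding in the tracial ultraproduct $\prod_\omega M_{d_i}(\mathbb C)$. It sends group elements to their permutation matrices on the cosets of $\Gamma_i$, and sends $L^\infty(X)$ into the diagonal. This is the standard sofic approximation of a Bernoulli shift [EL, Pă]. To obtain it, label the cosets independently by elements of $X_0$. The Farber condition and Chebyshev's inequality make the frequency of each cylinder set converge to its measure.

Finite matrices over $L^\infty(X,\mathbb Z)\rtimes\Gamma$ then lift to norm-bounded sequences of integer matrices. For the differentials of $C$, we may take the differentials of $\Gamma_i\backslash E\Gamma$ as lifts.

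For a module $V\subset\ell^2(X\times\Gamma\times\{1,\dots,k\})$, define
$$\operatorname{ht}V=\inf\lim_\omega\frac{\operatorname{ht}_0V_i}{d_i}.$$
The infimum is over sequences of rational subspaces $V_i\subset\mathbb R^{kd_i}$ whose projections represent $\operatorname{pr}_V$. This number is nonnegative, vanishes on coordinate modules, and is subadditive on direct sums. It satisfies (H3) by a diagonal argument along $\omega$.

Let $A_i$ be an integer matrix, and let $L_i$ be the lattice of integer points in $V_i$. Computing the covolume of $A_iL_i$ gives
$$\operatorname{ht}_0V_i+\log{\det}'(A_i|V_i)=\operatorname{ht}_0(V_i\cap\ker A_i)+\operatorname{ht}_0(A_iV_i)+\log\iota_i,\tag{10}$$
where $\iota_i\ge1$ is the index of $A_iL_i$ in the lattice of integer points of $A_iV_i$.

Suppose $(A_i)$ lifts a finite integral matrix $A$, and $\lim_\omega\operatorname{ht}_0(V_i)/d_i<\infty$. By (10), the normalized logarithmic determinants are bounded below along $\omega$. The proof of Lemma 2.1(c) applies in the ultraproduct. It shows that their limit is at most $\operatorname{ld}(A|V)$, and that $V_i\cap\ker A_i$ and $A_iV_i$ represent $V\cap\ker A$ and $\overline{AV}$. Hence, when $\operatorname{ht}V<\infty$,
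$$\operatorname{ht}(V\cap\ker A)+\operatorname{ht}\overline{AV}\le\operatorname{ht}V+\operatorname{ld}(A|V).\tag{11}$$
By Lemma 2.2(a), Lemma 2.1(c) and (H3), inequality (11) extends to all bounded integral maps.

The action on $X$ is ergodic and nonatomic, so subsets of equal measure are equidecomposable. Every cell set therefore embeds in some $X\times\Gamma\times\{1,\dots,k\}$. Applying (11) to isomorphisms of cell sets and their inverses shows that $\operatorname{ht}$ is independent of the embedding.

Applying (11) to a coordinate projection gives property 1. Axioms (H1) and (H2) follow. Property 2 follows from $\operatorname{ht}_0V_i^\perp=\operatorname{ht}_0V_i$, which holds because the standard lattice is unimodular.

For property 3, use (10) with $V_i$ the whole space and $A_i$ the differential $\partial_{j+1}$ of $\Gamma_i\backslash E\Gamma$. Then $\iota_i=|H_j(\Gamma_i;\mathbb Z)_{\rm tors}|$. ∎

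Use this height, and put $t_j=t_j(C)$. By Theorem 4.2(a), also $t_j=t_j(C(\Sigma))$. If $m>0$, additivity and Theorem B give
$$\sum_j(-1)^jt_j=\rho^{(2)}(\Gamma)=T^{(2)}(Z)\operatorname{vol}(\Gamma\backslash Z).\tag{12}$$

**Lemma 7.2.** We have $t_j=t_{n-1-j}$ for all $j\in\mathbb Z$.

*Proof.* Let $D_j=C_{n-j}(\Sigma)$, with the adjoint differentials. Its fibres compute the compactly supported cohomology of $\Sigma_x$.

The cover defining $\Sigma_x$ is locally finite and consists of bounded convex sets. So the map $\Sigma_x\to Z$ given by geodesic coning of ordered simplices is a proper homotopy equivalence. Since $Z\cong\mathbb R^n$, each fibre of $D$ has homology $\mathbb Z$ in degree $0$ and zero elsewhere. The orientation of $Z$, which $G$ preserves, gives a measurable invariant generator.

Send each vertex of $\Sigma$, measurably and equivariantly, to a cycle representing this generator. By Lemma 2.2(c), this extends to a chain map $C(\Sigma)\to D$. It is an isomorphism on the homology of the fibres, hence a homotopy equivalence.

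Properties 1 and 2 give $t(A^*)=t(A)$. Therefore
$$t_j=t_j(D)=t(\partial_{n-j}^*)=t_{n-1-j}.\qquad∎$$

The next argument adapts Slutsky's sparse covers [Sl], which build on [FMW].

**Lemma 7.3.** If $Z$ has real rank $\ell\ge2$, then $t_0=t_1=0$.

*Proof.* The volume of a ball of radius $r\ge1$ satisfies
$$v(r)\asymp r^{(\ell-1)/2}e^{\kappa r}$$
for some $\kappa>0$; see [Kn] or [Sl, Lemma 2.1]. Hence $v(2r+4)/v(r)^2\to0$. Since $Y$ is separated and $3/2$-dense, there is a constant $a$ such that every ball of radius $r\ge4$ contains between $v(r)/a$ and $a\,v(r)$ points of $Y$.

Let $\varphi(y)$ be the point of $Y\cap B(y,r)$ with least mark. Fix $\lambda>0$, and call a point *low* if its mark is at most $\theta=\lambda/v(r)$. Given the positions of the points of $Y$, their marks are independent and uniform. So $\varphi(y)$ fails to be low with probability at most $e^{-\lambda/a}$.

If both ends of an edge of $\Sigma$ map to low points, its image is a pair of low points, possibly equal, at distance at most $2r+4$. Thus
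$$|(\varphi\Sigma)_1|\le2e^{-\lambda/a}|\Sigma_1|+|Y|\big(\theta+a\,\theta^2v(2r+4)\big).$$
Choosing $\lambda$ large and then $r$ large makes this less than any given $\varepsilon>0$.

The complex $C(\Sigma)$ is a retract of $C(\varphi\Sigma)$, and $|(\varphi\Sigma)_2|\le|\Sigma_2|$. Theorem 4.2(a), (4) and (9) give
$$t_0\le2\varepsilon,\qquad t_1\le3\sqrt{\varepsilon\,|\Sigma_2|}.$$
Let $\varepsilon\to0$. ∎

For both groups in Theorem C we have $n=5$, $\ell=2$ and $m=1$. Lemmas 7.2 and 7.3 give $t_j=0$ for $j\neq2$. By (12),
$$t_2=T^{(2)}(Z)\operatorname{vol}(\Gamma\backslash Z).$$
Now apply property 3 of Proposition 7.1. Since $\omega$ was arbitrary and $\operatorname{vol}(\Gamma_i\backslash Z)=d_i\operatorname{vol}(\Gamma\backslash Z)$, Theorem C follows. ∎
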